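# Optimal Étale Towers, Shimura Curves and Frobenius-Projective Structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elkies asked whether every recursive tower of curves attaining the Drinfeld–Vlăduţ bound is modular. We study this question for étale towers over $\mathbb F_{q^2}$, where $q=p^f$ is odd and $q\ne 3,5,9$. We attach a deformation ring to every optimal étale recursive tower and prove that it is a discrete valuation ring. Hence the tower is, up to a finite étale cover, the reduction of a tower of Shimura curves, unless its covers deform to arbitrarily high order in characteristic $p$. The ring is the Witt ring exactly when the defining correspondence preserves no Frobenius-projective structure of level $f$. In particular, an optimal étale recursive tower that lifts modulo $p^2$ is a Shimura tower.

## Introduction

A compact hyperbolic Riemann surface has a canonical projective structure, given by uniformization, and every étale correspondence preserves it. By a theorem of Margulis, it follows that an étale correspondence with unbounded dynamics is a Hecke correspondence of Shimura curves (cf. [Ma], [Mo2]). As in [Mo2], a *Shimura curve* means here a quotient of the upper half-plane by an arithmetic Fuchsian group, with no congruence condition.

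In characteristic $p$, the counterparts of projective structures are the Frobenius-projective structures of Y. Hoshi [Ho]. Y. Wakabayashi [Wa] showed that they share one feature of the complex theory: they produce canonical quantizations. We are concerned with the other feature, uniformization. Can Shimura curves be recognized from their correspondences in characteristic $p$?

A well-known form of this problem concerns rational points. Let $\pi_1,\pi_2:Z\to X$ be finite étale maps of degree $d\geq2$ between smooth proper curves of genus at least $2$ over $\mathbb F_{q^2}$. Suppose that all the curves
$$X_n=Z\times_X\cdots\times_XZ\qquad(n\text{ factors})$$
are geometrically connected. They form an *étale recursive tower*. It is *optimal* if $\#X_n(\mathbb F_{q^2})/g(X_n)$ tends to the Drinfeld–Vlăduţ bound $q-1$. A recursive tower that is étale from some level on takes this form once its first levels are dropped. Shimura curves give optimal examples (cf. [Ih1], [El]), and N. Elkies [El] asked whether every optimal recursive tower is modular.

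Our aim is to derive modularity from the point count. Put $k=\overline{\mathbb F}_p$ and $W=W(k)$. Let $R$ be the inverse limit of the universal deformation rings of the connected finite étale covers of $Z\rightrightarrows X$. For an optimal tower, with $q=p^f$ odd and $q\neq3,5,9$, we prove the following (cf. Theorems 4.1 and 5.1).

> **(A)** $R$ is a complete discrete valuation ring. Either $R\cong k[[t]]$, or a finite étale cover of the correspondence is the reduction of a Hecke correspondence of Shimura curves.
>
> **(B)** The correspondence lifts to $W$ if and only if it lifts to $W/p^2$, if and only if it preserves no Frobenius-projective structure of level $f$. In this case $(X_n)$ itself is the reduction of a tower of Shimura curves.

We do not classify the towers with $R\cong k[[t]]$. We expect them to be related to modular curves of $\mathcal D$-elliptic sheaves, which also attain the bound (cf. [Pa]).

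The closest earlier work is the following. Y. Ihara [Ih2] studied liftings of a curve together with the graph of Frobenius and its transpose, and described the first infinitesimal step by a differential of degree $q-1$. His lifting problem is discussed as open in [Ih3]. The Frobenius pairs of §4 are a form of his congruence relations. R. Krishnamoorthy [Kr1] asked for a characteristic $p$ version of the Margulis–Mochizuki theorem. In [Kr2], using [Xi], he lifted correspondences that preserve an everywhere versal $p$-divisible group of height two. The canonical liftings of S. Mochizuki [Mo1] require an ordinary indigenous bundle. We assume no $p$-divisible group, no local system and no ordinariness.

Section 1 fixes notation and recalls the invariant finite set $S$ that plays the role of the supersingular locus. Section 2 proves a vanishing theorem, which reduces each obstruction to lifting Frobenius to a single scalar. Frobenius and its transpose give two such scalars, and the main difficulty is to show that they agree. Section 3 shows that $S$ fails, in a strong sense, to lift modulo $p^2$. Section 4 deduces that the two scalars agree and proves (A). Section 5 proves (B).

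## 1. Preliminaries

Throughout, $q=p^f$ is odd and different from $3,5,9$. We put $e=(q-1)/2$, $r=q/p$ and $W_n=W/p^n$. The restriction on $q$ says that
$$1+r<e.\tag{1}$$

### 1.1. Correspondences

A **correspondence** $\mathfrak X$ is a pair of finite étale surjections $\pi_1,\pi_2:Z\to X$ of smooth proper curves over $k$. The curves may be disconnected, and all their components have genus at least $2$.

An object on $\mathfrak X$ (a sheaf, torsor or cover) is an object on $X$ with an isomorphism between its two pull-backs to $Z$. Sections and morphisms compatible with these isomorphisms are called **invariant**. A finite separable cover of $\mathfrak X$ is again a correspondence. By an **étale cover** we always mean a finite étale cover that is connected as a correspondence. We call $\mathfrak X$ **coreless** if its only invariant rational functions are the elements of $k$.

Sheaves on $\mathfrak X$ are the étale sheaves on the quotient stack of $X$ by the groupoid freely generated by $Z$. We write $H^i(\mathcal F)$ for their cohomology. The fibers of $X$ and $Z$ over a point of this stack form a tree, so there is an exact sequence
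$$\cdots\to H^i(\mathcal F)\to H^i(X,\mathcal F)\xrightarrow{\pi_1^*-\pi_2^*}H^i(Z,\mathcal F)\to H^{i+1}(\mathcal F)\to\cdots.$$
In particular, coherent cohomology is finite-dimensional. It is computed by Čech cochains for an affine open covering $\{U_i\}$ of $X$. Here $U_{ij}$ means $U_i\times_{\mathfrak X}U_j$, a disjoint union of affine curves, and $\delta$ denotes the coboundary.

Let $K$ be the canonical bundle and $T=K^{-1}$. Let $c\in H^1(K)$ be the class of $d\log$ of the transition functions of $K$. It is the obstruction to an invariant connection on $K$. If $\mathfrak X$ is connected and $L$ is a line bundle on it, the ratio of the degrees of $L$ and $K$ is the same on all components of $X$. We denote this ratio by $\deg L$.

### 1.2. Clumps

A **clump** is a nonempty finite set $S\subset X(k)$ with $\pi_1^{-1}S=\pi_2^{-1}S$. We view it both as a reduced divisor and as a graph with edge set $\pi_1^{-1}S$. Assertion (iii) below is a version of results of Hallouin–Perret [HP] and Krishnamoorthy [Kr1].

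**Lemma 1.1.** *Let $\mathfrak X$ be coreless with a clump $S$.*

(i) *Every connected finite separable cover of $\mathfrak X$ is coreless.*

(ii) *Line bundles of degree $0$ on $\mathfrak X$ are torsion.*

(iii) *$S$ is the only clump. Hence the graph $S$ is connected, and a line bundle with a nonzero invariant rational section is isomorphic to some $\mathcal O(mS)$.*

(iv) *Let $\mathfrak Y\to\mathfrak X$ be a finite separable cover, and let $\Sigma$ be an invariant set of unramified points mapping bijectively to $S$. Then $\Sigma$ lies in a connected component of $\mathfrak Y$ that maps isomorphically to $\mathfrak X$.*

*Proof.* (i) The characteristic polynomial of an invariant function on the cover has invariant, hence constant, coefficients.

(ii) Since $k=\overline{\mathbb F}_p$, some power of the bundle is trivial on $X$. Its gluing is then an element of the torsion group $H^0(Z,\mathcal O^\times)$.

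(iii) If $S_1\ne S$ is a clump, then $\mathcal O(aS-bS_1)$ is trivial for some $a,b>0$ by (ii). This gives a nonconstant invariant function.

(iv) The graph $\Sigma\cong S$ is connected, so it lies in one component. By (i) and (iii), it is the whole preimage of $S$ in that component. The component therefore has degree one. ∎

### 1.3. Optimal correspondences

**Definition 1.2.** A coreless correspondence is **optimal** if it has a clump $S$ with $\deg\mathcal O(S)=e$, and a model over $\mathbb F_{q^2}$ in which all vertices and edges of $S$ are rational.

**Lemma 1.3.** (i) *The correspondence defining an optimal étale recursive tower is optimal.*

(ii) *Every étale cover of an optimal correspondence is optimal, with a compatible model.*

*Proof.* (i) Suppose that $h$ is a nonconstant invariant function. Then every $k(X_n)$ embeds in the normal closure of $k(Z)/k(h)$. This is impossible, since $[k(X_n):k(X)]=d^n$.

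The rest is a standard graph argument (cf. [Be], [HP]). Let $M$ be the adjacency matrix of the directed graph $Z(\mathbb F_{q^2})\rightrightarrows X(\mathbb F_{q^2})$. Its row and column sums are at most $d$. Thus the vectors $(M/d)^n\mathbf 1$ decrease to a vector $v$ with $Mv=dv$. Let $S$ be the support of $v$.

Summing coordinates shows that each point of $S$ has $d$ rational incoming edges. These edges start in $S$, because $Mv=dv$. So $\pi_2^{-1}S$ is rational and is contained in $\pi_1^{-1}S$. The two sets have the same size, so they are equal, and $v=1$ on $S$. Therefore
$$\#S=\lim d^{-n}\#X_n(\mathbb F_{q^2})=(q-1)(g(X)-1).$$

(ii) Let $\mathfrak Y$ be the cover. The Frobenius map $\mathfrak Y\to\mathfrak Y^{(q^2)}$ lies over the Frobenius endomorphism of $\mathfrak X$, which fixes the graph $S$. Its restriction to the clump thus defines an invariant subset of $\mathfrak Y\times_{\mathfrak X}\mathfrak Y^{(q^2)}$ that maps bijectively to both clumps. By Lemma 1.1(iv), this subset lies in the graph of an isomorphism $\mathfrak Y\cong\mathfrak Y^{(q^2)}$ over $\mathfrak X$. That isomorphism is the required descent datum. ∎

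### 1.4. Liftings of Frobenius

We regard a line bundle $L$ as the subsheaf of $p$-th powers in $L^p$. It is the kernel of the canonical connection $d$, and the Cartier operator $C$ gives an exact sequence
$$0\to L^p/L\xrightarrow{d}K\otimes L^p\xrightarrow{C}K\otimes L\to0.\tag{2}$$

Local liftings $\Phi$ of the $p$-Frobenius to $W_2$ form a torsor under $T^p$ (cf. [DI]). The section $\zeta(\Phi)=d\Phi/p$ of $K^{1-p}$ satisfies
$$C\zeta(\Phi)=1,\qquad\zeta(\Phi+\eta)=\zeta(\Phi)+d\eta.\tag{3}$$

Let $F:\mathfrak X\to\mathfrak X'=\mathfrak X^{(q)}$ be the relative $q$-Frobenius. For $V$ étale over $X$, consider liftings $\tilde F:\tilde V\to\tilde V'$ of $F:V\to V'$ to $W_2$. Infinitesimal automorphisms of $\tilde V$ do not change $\tilde F$, since $dF=0$. Those of $\tilde V'$ act freely, through $T\subset T^q$. Hence the isomorphism classes of triples $(\tilde V,\tilde V',\tilde F)$ form a torsor $\mathcal K$ on $\mathfrak X$. We denote its class by
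$$\kappa\in H^1(T^q/T).$$
The image of $\kappa$ in $H^2(T)$ is the obstruction to lifting $\mathfrak X'$, or equivalently $\mathfrak X$, to $W_2$.

A composite of $f$ liftings of the $p$-Frobenius depends only on the last one. So, by (3), $\mathcal K$ is induced from the $T^p/T$-torsor $C^{-1}(1)\subset K^{1-p}$.

## 2. Cohomology of an optimal correspondence

From now on $\mathfrak X$ is optimal. By Lemma 1.1(iii), a line bundle whose degree is not in $e\mathbb Z$ has no nonzero invariant rational section. In particular, $H^0(K)=H^0(K^2)=0$. Vanishing of this kind underlies the proof of Ihara's lemma in [DT]. We extend it to $H^1$.

### 2.1. A vanishing theorem

**Lemma 2.1.** *Suppose that $L^{p^m}(MS)\cong L$ with $m,M>0$. Then the map $\varphi:L\subset L^{p^m}(MS)\cong L$ is nilpotent on $H^1(L)$.*

*Proof.* Otherwise this semilinear operator fixes a nonzero class. The corresponding $L$-torsor then has an invariant $\varphi$-equivariant self-map. Locally this map is $\xi\mapsto u\xi^{p^m}+v$, where $u$ is an equation of $MS$.

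Its fixed scheme is étale over $X$, is finite over $X\setminus S$, and has exactly one point above each point of $S$. Apply Lemma 1.1(iv) to the normalization of $X$ in this scheme. We obtain an invariant section of the torsor, a contradiction. ∎

**Proposition 2.2.** *Let $\deg L$ be an integer in $[-e,0)$ that is congruent modulo $e$ to $1$ or to a difference $p^a-p^b$. Then $H^1(L)=0$.*

*Proof.* Put $L_0=L$ and $L_{i+1}=L_i^p(m_iS)$, where $m_i$ is chosen so that $\deg L_{i+1}\in[-e,0)$. Then $0\le m_i<p$. Hence $d$ embeds $L_{i+1}/L_i$ in the sheaf of rational sections of $K\otimes L_i^p$.

Since $q\equiv1\pmod e$, the degree of $K\otimes L_i^p$ is congruent to $1+p^{a'}$ or to $1+p^{a'}-p^{b'}$, with $0\le a',b'<f$. These integers are nonzero, the second because it is odd. By (1), their absolute values are less than $e$. Thus $H^0(L_{i+1}/L_i)=0$, and each map $H^1(L_i)\to H^1(L_{i+1})$ is injective.

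The group $\operatorname{Pic}(\mathfrak X)/\langle S\rangle$ is torsion, and $L_i$ is determined by its class in this group. So $L_{i+m}\cong L_i$ for some $i$ and some $m>0$. The resulting endomorphism of $H^1(L_i)$ is injective, and it is nilpotent by Lemma 2.1. Hence $H^1(L_i)=0$, and so $H^1(L)=0$. ∎

**Lemma 2.3.** *Frobenius is bijective on $H^1(\mathcal O)$, and every class in $H^1(\mathcal O)$ vanishes on some étale cover. The group $\operatorname{Pic}(\mathfrak X)$ has no $p$-torsion.*

*Proof.* We have $H^0(\mathcal O/\mathcal O^p)\subset H^0(K)=0$, where $\mathcal O^p$ denotes the $p$-th powers. So Frobenius is bijective on $H^1(\mathcal O)$. This space is therefore spanned by classes of Artin–Schreier covers. If $s$ trivializes $L^p$, then $ds/s\in H^0(K)=0$, so $s$ is the $p$-th power of a trivialization of $L$. ∎

### 2.2. Normalized correspondences

The bundle $K^{1-q}(2S)$ has degree $0$. It therefore becomes trivial on a cyclic étale cover of degree prime to $p$. We call $\mathfrak X$ **normalized** if this bundle is trivial, and we assume this until the end of §3.

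Fix a generator $\omega\in H^0(K^{1-q}(2S))$. Contraction with $\omega$ gives $T(-S)\cong T^q(S)$. Since $\mathcal O(-S)|_S=K|_S$, the bundle $T^q(S)|_S$ is trivial and $T^q|_S\cong K|_S$. Fix a generator $\varrho$ of the line $H^0(T^q(S)|_S)$. We write $a\sim b$ if two classes differ by a nonzero scalar.

**Lemma 2.4.** (i) *$H^0(K|_S)=0$.*

(ii) *$c|_S\ne0$ in $H^1(K|_S)$.*

(iii) *$H^1(K^{1-q})=H^1(T^q(S))=0$.*

*Proof.* (i) Otherwise $\mathcal O(S)|_S$ is trivial. The image of its generator in $H^1(\mathcal O)$ vanishes on an étale cover. That cover then has an invariant function with poles, contradicting Lemma 1.1(i).

(ii) We have $H^1(K(-S))=0$ by Proposition 2.2, so it suffices to show that $c\neq0$. An invariant connection on $K$ induces one on $K^{q-1}\cong\mathcal O(2S)$. The logarithmic derivative of the section $1$ would be an invariant form with residue $2$ along $S$. But $K$ has no nonzero invariant rational section.

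(iii) We have $H^1(\mathcal O(-S))=0$ by Proposition 2.2. Together with (i), this gives $H^1(\mathcal O(-2S))=0$, which is the first claim.

For the second, consider the sequence
$$0\to T^q|_S\to T^q(S)/T^q(-S)\to T^q(S)|_S\to0.\tag{4}$$
Under a change of parameter $\bar x=\alpha(x+\gamma x^2+\cdots)$, we have $\bar x^{-1}=\alpha^{-1}(x^{-1}-\gamma+\cdots)$ and $d\log(d\bar x/dx)=(2\gamma+\cdots)dx$. So the connecting map of (4) sends $\varrho$ to $\pm\frac12\varrho\, c|_S$. By (i) and (ii), the middle term of (4) has no nonzero invariant section.

The same holds for $T^q(-S)/T(-S)\subset T^q/T$, because (2) filters $T^q/T$ by subsheaves of negative line bundles. Hence $H^0(T^q(S)/T(-S))=0$. The map $T(-S)\subset T^q(S)\cong T(-S)$ is thus injective on $H^1$. It is also nilpotent by Lemma 2.1, which proves the claim. ∎

### 2.3. The two types

Our obstructions will take values in the sheaf
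$$\mathcal B=T^q(S)/T.$$
We call the image of a section in $T^q(S)|_S$ its **polar part**.

**Proposition 2.5.** (i) *$H^0(T^q/T^p)=H^1(T^q/T^p)=H^0(T^q/T)=0$, and $\kappa$ is a basis of $H^1(T^q/T)$.*

(ii) *Every class in $H^1(\mathcal B)$ becomes a multiple of $\kappa$ on some étale cover. If $f\ge2$, every class in $H^1(T^q(S)/T^p)$ vanishes on some étale cover.*

*Proof.* (i) For $1\le j\le f$, the sequence (2) reads
$$0\to T^{p^j}/T^{p^{j-1}}\to K^{1-p^j}\to K^{1-p^{j-1}}\to0.$$
The middle term has $H^0=H^1=0$, by Proposition 2.2 if $j<f$ and by Lemma 2.4 if $j=f$. So the left term has $H^0=0$ and $H^1\cong H^0(K^{1-p^{j-1}})$. The latter group is zero for $j\geq2$. For $j=1$ it is a line, corresponding to the torsor $C^{-1}(1)$.

(ii) The map $\eta\mapsto d\eta/\omega$ sends each of the two sheaves to $\mathcal O$. Its restriction to $S$ is the polar part, followed by a trivialization of $T^q(S)|_S$. By Lemma 2.3, the polar part of any class in $H^1$ therefore vanishes on some étale cover. Now apply (i) on that cover. ∎

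The connecting map $H^0(T^q(S)|_S)\to H^1(T^q/T)$ is a map between the lines $k\varrho$ and $k\kappa$. We say that $\mathfrak X$ has **type I** if it is bijective, and **type II** if it is zero. The type is unchanged by étale covers.

**Corollary 2.6.** *We have $H^1(T)\cong H^0(\mathcal B)$. Moreover:*

(I) *In type I, $H^0(\mathcal B)=H^1(\mathcal B)=0$, and $\mathfrak X$ lifts to $W_2$.*

(II) *In type II, $H^0(\mathcal B)$ is spanned by a section $b$ with polar part $\varrho$. The class $\kappa$ is nonzero in $H^1(\mathcal B)$, and $\mathfrak X$ does not lift to $W_2$.*

*Proof.* The first assertion holds because $T^q(S)$ has $H^0=H^1=0$.

In type I, $H^0(\mathcal B)=0$ on every étale cover. By Proposition 2.5(ii), any $\mathcal B$-torsor has a section on some Galois étale cover. This section is unique, so it descends. Also, $\kappa$ comes from $H^1(T^q)$, so its image in $H^2(T)$ is zero.

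In type II, the first two assertions follow from the long exact sequence. If $\mathfrak X$ lifted to $W_2$, then $\kappa$ would come from $H^1(T^q)$. It would then vanish in $H^1(\mathcal B)$, since $H^1(T^q(S))=0$. ∎

## 3. The obstruction to lifting the clump

Choose the covering so that each $U_i$ has a coordinate $x_i$ and contains at most one point of $S$, at which $x_i$ vanishes. Choose liftings $(\tilde U_i,\tilde S_i)$ of $(U_i,S\cap U_i)$ to $W_2$, and isomorphisms $g_{ij}$ between the induced liftings of these pairs over $U_{ij}$. Then
$$g_{ij}g_{jk}=(1+p\,o_{ijk})\,g_{ik}$$
defines a class $o\in H^2(T(-S))$. This section proves the following.

**Proposition 3.1.** *The image of $\langle o,\omega\rangle\in H^2(T^q(S))$ in $H^2(\mathcal B)$ is nonzero.*

### 3.1. The case $f=1$

Locally $\omega=w\,dx\otimes\partial_x^{\otimes p}$, where $w$ has double poles along $S$. For a regular function $h$, put
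$$\operatorname{Res}(h\omega)=\operatorname{Res}(hw\,dx)\,\partial_x^{\otimes p}\in T^p|_S.$$
This does not depend on $x$. By Lemma 2.4(i), $\operatorname{Res}(\omega)=0$. Hence $h\mapsto\operatorname{Res}(h\omega)$ kills $p$-th powers. It also kills the functions $d\eta/\omega$ with $\eta\in T^p(S)$.

Lift $x_i$ to $\tilde x_i$ vanishing on $\tilde S_i$. Lift $\omega$ to $\tilde\omega_i=\tilde w_i\,d\tilde x_i\otimes\partial_{\tilde x_i}^{\otimes p}$, where $\tilde w_i\,d\tilde x_i$ has a double pole and zero residue along $\tilde S_i$. Write
$$g_{ij}\tilde\omega_j-\tilde\omega_i=p\,z_{ij}\,\omega,\qquad z_{ij}\in\mathcal O.$$
Taking coboundaries shows that $(\delta z)\omega$ is the Lie derivative of $\omega$ along $o$, which is $d\langle o,\omega\rangle$.

Suppose that $\langle o,\omega\rangle=\delta\eta$ in $\mathcal B$. Then $z-d\eta/\omega$ is a cocycle in $\mathcal O$, and it is cohomologous to a $p$-th power by Lemma 2.3. Thus $\operatorname{Res}(z_{ij}\omega)$ is a coboundary.

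On the other hand, if $g_{ij}\tilde x_j=\alpha(\tilde x_i+\gamma\tilde x_i^2+\cdots)$, then
$$g_{ij}\partial_{\tilde x_j}^{\otimes p}=\alpha^{-p}(1-2p\gamma\tilde x_i+\cdots)\,\partial_{\tilde x_i}^{\otimes p}.$$
So $\operatorname{Res}(z_{ij}\omega)$ is $-2\gamma$ times the leading coefficient of $\omega$. Its class is $\sim\varrho\,c|_S$, which is nonzero by Lemma 2.4(ii). This contradiction proves the proposition for $f=1$.

### 3.2. The case $f\geq2$

By Lemma 2.4(iii) and Proposition 2.5(i), $H^1(T^p)\cong H^1(T^q)$ is a line. Let $\varepsilon\in H^1(T^p)$ be the class whose $r$-th power is the connecting image of $\varrho$ in $H^1(T^q)$.

**Lemma 3.2.** *$c\cup\varepsilon\neq0$ in $H^2(K^{1-p})$.*

*Proof.* Up to sign, the $r$-th power of this class is the image of $\varrho\,c^r|_S$ under
$$H^1(K^{r-q}(S)|_S)\to H^2(K^{r-q}).$$
The class $\varrho\,c^r|_S$ is nonzero, since the $r$-th power map is bijective on sheaves over $S$. The displayed map is injective by Proposition 2.2, since $\deg K^{r-q}(S)=r-1-e$. ∎

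**Lemma 3.3.** *There is $\Psi\in H^2(T^p)$ with $\Psi^r\sim\langle o,\omega\rangle$ in $H^2(T^q(S))$ and $d\Psi\sim c\cup\varepsilon$.*

*Proof in type II.* Represent $b$ by sections $\beta_i\in T^q(S)$, with $\beta_j-\beta_i=u_{ij}^q$ and $u_{ij}\in T$. Then $u^p\sim\varepsilon$ and $d\beta_i\sim\omega$. Lift $\beta_i$ to $\tilde\beta_i$ with a simple pole along $\tilde S_i$, and write
$$g_{ij}\tilde\beta_j-\tilde\beta_i=\tilde u_{ij}^{\,q}+p\,\eta_{ij},\qquad\eta_{ij}\in T^q(S).$$

Let $Q(u,v)=(u^p+v^p-(u+v)^p)/p$, and put $\Psi_{ijk}=Q(u_{ij},u_{jk})$. We have $u^q+v^q-(u+v)^q\equiv pQ(u,v)^r\pmod{p^2}$. Taking coboundaries therefore gives
$$\langle o,d\beta\rangle=\Psi^r+\delta\eta.$$

Next, choose connections $\nabla_i$ on $T|_{U_i}$, and put $\theta_{ij}=u_{ij}^{p-1}\nabla_iu_{ij}$. Differentiating $Q$ gives
$$(\delta\theta)_{ijk}=d\Psi_{ijk}+(\nabla_j-\nabla_i)\,u_{jk}^p.$$
Since $\nabla_j-\nabla_i$ represents $\pm c$, we obtain $d\Psi\sim c\cup\varepsilon$.

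*Proof in type I.* Fix a lifting of $\mathfrak X$ to $W_2$, and let $P$ be the $T^p$-torsor of local liftings of the $p$-Frobenius on it. Since $\kappa\ne0$, we have $[P]\sim\varepsilon$. After rescaling $\varrho$, there is thus an invariant map
$$P\to T^q(S),\quad\Phi\mapsto\beta_\Phi,\qquad\beta_{\Phi+\eta}=\beta_\Phi-\eta^r,\tag{5}$$
whose values have polar part $\varrho$.

We first compute $o$. It is the connecting image of the class $\gamma\in H^1(T|_S)$ of the torsor of liftings of $S$. If $\tilde x$ is an equation of such a lifting, write $\Phi^*\tilde x=\tilde x^p+p\theta$. The value $\theta|_S\in T^p|_S$ increases by $\eta|_S$ when $\Phi$ is changed by $\eta$. It decreases by $\xi^p$ when the lifting of $S$ is moved by $\xi$. Hence $\gamma^p=\pm[P]|_S$, and (4) gives $\gamma^q\sim\varrho\,c|_S$.

Up to a scalar, the last class is defined over $\mathbb F_{q^2}$, where $q$-th roots are the same as $q$-th powers. So $\gamma\sim c^q|_S$ under any isomorphism $T|_S\cong K^q|_S$. Consequently, $\langle o,\omega\rangle$ is, up to a nonzero scalar, the image of $\varrho^2c^q|_S$ under
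$$H^1(T^q(2S)|_S)\to H^2(T^q(S)).\tag{6}$$

We now construct $\Psi$. Let $h_{ij}$ be transition functions of the lifted canonical bundle, and let $c_{ij}=d\log h_{ij}\bmod p$. Define $\ell_{ij}:P\to\mathcal O$ by $\Phi^*h_{ij}=h_{ij}^p(1+p\,\ell_{ij}(\Phi))$. Then $\ell$ is a cocycle, and
$$\ell_{ij}(\Phi+\eta)=\ell_{ij}(\Phi)+c_{ij}^p\eta,\qquad d(\ell_{ij}(\Phi))=c_{ij}^p\zeta(\Phi)-c_{ij}.\tag{7}$$
Choose $\Phi_i\in P(U_i)$, and define quadratic maps $v_{ij}:P\to T^p$ by
$$v_{ij}(\Phi_i+\eta)=\ell_{ij}(\Phi_i)\,\eta+\tfrac12c_{ij}^p\eta^2.$$
The derivative of $v_{ij}$ with respect to $\eta$ is $\ell_{ij}$. So $\Psi=\delta v$ is constant along $P$, that is, it is a $2$-cocycle in $T^p$.

Raise $v_{ij}$ to the $r$-th power and substitute $\beta_{\Phi_i}$ for $\eta^r$. By (5), this operation does not depend on the origin $\Phi_i$. It gives
$$\Psi^r=\delta\big(\ell_{ij}(\Phi_i)^r\beta_{\Phi_i}+\tfrac12c_{ij}^q\beta_{\Phi_i}^2\big).$$
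Thus $\Psi^r$ is the image of $\frac12\varrho^2c^q|_S$ under (6), and $\Psi^r\sim\langle o,\omega\rangle$.

Finally, $d\Psi$ is the coboundary of the cochain
$$\Phi\mapsto d(v_{ij}(\Phi))-\ell_{ij}(\Phi)\zeta(\Phi).$$
By (3) and (7), this is an affine map $P\to K^{1-p}$ with linear part $-c_{ij}$. Hence $d\Psi=\pm c\cup[P]$. ∎

We can now finish the proof of Proposition 3.1. Suppose that $\langle o,\omega\rangle$ vanishes in $H^2(\mathcal B)$. Then the image of $\Psi$ in $H^2(T^p/T)$ comes from $H^1(T^q(S)/T^p)$. By Proposition 2.5(ii), it vanishes on an étale cover. So $d\Psi$ vanishes there, contradicting Lemma 3.2 for that cover. ∎

## 4. The main theorem

### 4.1. Statement of the main theorem

Let $\mathfrak Y=(Z_Y\rightrightarrows Y)$ be a correspondence. Hyperbolic curves have no infinitesimal automorphisms, and étale covers lift uniquely. So the deformation functor of $\mathfrak Y$ on Artin local $W$-algebras with residue field $k$ is the equalizer of two maps $\operatorname{Def}(Y)\to\operatorname{Def}(Z_Y)$. It is therefore pro-represented by a ring $R_{\mathfrak Y}$, and its tangent space is $H^1(\mathfrak Y,T)$.

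If $\mathfrak Y_1\to\mathfrak Y$ is a Galois étale cover with group $\Delta$, étale descent gives
$$R_{\mathfrak Y}=R_{\mathfrak Y_1}/(\sigma a-a:\ \sigma\in\Delta,\ a\in R_{\mathfrak Y_1}).\tag{8}$$
We put $R=\varprojlim R_{\mathfrak Y}$, where $\mathfrak Y$ runs over the pointed Galois étale covers of $\mathfrak X$.

**Theorem 4.1.** *Let $\mathfrak X$ be an optimal correspondence, for instance one defining an optimal étale recursive tower over $\mathbb F_{q^2}$. Then $R$ is a complete discrete valuation ring, and exactly one of the following holds.*

(i) *$R$ is finite over $W$ and of characteristic $0$. Some étale cover of $\mathfrak X$ lifts to $R$, and the generic fiber of the lifting is a Hecke correspondence of Shimura curves.*

(ii) *$R\cong k[[t]]$. For each $n\geq2$, some étale cover of $\mathfrak X$ has a deformation over $k[t]/(t^n)$ that is nontrivial modulo $t^2$.*

The ring $R$ does not change when $\mathfrak X$ is replaced by an étale cover. We may therefore assume in the proof that $\mathfrak X$ is normalized.

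### 4.2. Step I: Frobenius pairs

The model over $\mathbb F_{q^2}$ provides a second $q$-Frobenius $F':\mathfrak X'\to\mathfrak X$, and $F'F$ fixes the graph $S$. The preceding sections also apply to the conjugate $\mathfrak X'$, whose objects we mark with a prime.

At $s\in S$, choose a rational local parameter $x$, and let $y$ be the conjugate parameter at $F(s)$. Then $F^*y=x^q$ and $F'^*x=y^q$. We use the same letters for liftings of these parameters.

**Definition 4.2.** A **Frobenius pair** over an Artin ring $A$ consists of deformations $\mathfrak X_A,\mathfrak X'_A$ and invariant liftings
$$\Phi:X_A\setminus S\to X'_A,\qquad\Phi':X'_A\setminus S'\to X_A$$
of $F,F'$, subject to the following condition. For each $s\in S$, there is a lifting $G\in A[[x,y]]$ of $(y-x^q)(x-y^q)$ with
$$G(x,\Phi^*y)=0\ \text{ in }A((x)),\qquad G(\Phi'^*x,y)=0\ \text{ in }A((y)).$$

The substitutions converge because the maximal ideal of $A$ is nilpotent. The maps $(F,F')$ form a Frobenius pair over $k$.

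The map $A[[x,y]]/(G)\to A((x))\times A((y))$ is injective, because both sides are flat over $A$ and it is injective over $k$. So the ideal $(G)$ is determined by $\Phi$ and $\Phi'$. It is invariant, since $F'F$ fixes the edges of $S$ and the same description therefore holds on $Z$.

A **prolongation** of $A$ is a $W$-algebra $A_1=O/(t^{n+1})$ with $A=A_1/(t^n)$. Here $n\ge1$, and $O$ is a discrete valuation ring over $W$ with residue field $k$ and uniformizer $t$. Fix a prolongation and a Frobenius pair over $A$.

For $V$ affine and étale over $X$, consider liftings $(V_1,V_1',\Phi_1)$ of $(V_A,V_A',\Phi)$ to $A_1$. At a point $v$ over $S$, we identify the completions at $v$ and $F(v)$ with those of $X$ and $X'$. For a lifting $G_1$ of $G$, write
$$G_1(x,\Phi_1^*y)=t^nh(x),\qquad h\in k((x)).$$
We call $\Phi_1$ **admissible** if $h\in k[[x]]$ at every such point. This condition does not depend on $G_1$.

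Changing $\Phi_1^*y$ by $t^n\eta$ changes $h$ by $(x-x^{q^2})\eta$. So admissible liftings exist locally and form a torsor under $T^q(S)$. As in §1.4, the isomorphism classes of admissible triples form a $\mathcal B$-torsor $\mathcal P(A_1)$ on $\mathfrak X$.

An invariant section of $\mathcal P(A_1)$ gives, by gluing, a deformation $\mathfrak X_1'$ over $A_1$ and an admissible map $\Phi_1$ to it. This map is canonically defined on *every* local lifting of $X_A\setminus S$, because $dF=0$. Exchanging the two sides, we obtain a $\mathcal B'$-torsor $\mathcal P'(A_1)$ on $\mathfrak X'$.

For admissible $\Phi_1$ and $\Phi_1'$, also write $G_1(\Phi_1'^*x,y)=t^nh'(y)$. Their **mismatch** at $s$ is
$$a=(h(0)-h'(0))\,x^{-1}\partial_y\in T^q(S)|_s.$$
It does not depend on $G_1$. Nor does it depend on the coordinates: if $x,y$ are rescaled by $\alpha,\beta$ to first order, then $G$ is multiplied by a unit with value $\alpha\beta$. For invariant sections of $\mathcal P$ and $\mathcal P'$, the mismatch thus lies in the line $k\varrho$.

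Changing $\Phi_1$ by $\eta$ adds the polar part of $\eta$ to $a$. The same holds for $\Phi_1'$, with the opposite sign. If $a=0$, then some $H\in k[[x,y]]$ restricts to $h$ and $h'$ on the two transversal branches. In that case $G_1-t^nH$ is a common equation of $\Phi_1$ and $\Phi_1'$. Hence *invariant sections of $\mathcal P(A_1)$ and $\mathcal P'(A_1)$ with zero mismatch form a Frobenius pair over $A_1$.*

### 4.3. Step II: Matching the two sides

Let $A_1,A_2$ be prolongations of $A$. Let
$$\psi:A_2\times_kW_2\to A_1,\qquad\psi(0,p)=\mu t^n\quad(\mu\in k),$$
be a $W$-homomorphism compatible with the maps to $A$.

Given liftings $V_2$ over $A_2$ and $\tilde V$ over $W_2$ of the same curve $V$, define $V_2*\tilde V$ by the structure sheaf
$$(\mathcal O_{V_2}\times_{\mathcal O_V}\mathcal O_{\tilde V})\otimes_\psi A_1.$$
It is a lifting of $V_2\otimes A$ to $A_1$ (cf. [Sc], Lemma 3.4). This operation applies equally to pairs of morphisms with the same reduction. Changing the morphism over $W_2$ by $p\eta$ changes the result by $\mu t^n\eta$.

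If $\Phi_2$ is admissible and $\tilde F$ is a lifting of $F$ without poles, then $\Phi_2*\tilde F$ is admissible. To see this, use the equation $(y-\tilde F^*y)(x-y^q)$ over $W_2$. The same holds for $\Phi_2'*\tilde F'$.

Now let $\Phi_1$ and $\Phi_2'$ be invariant sections of $\mathcal P(A_1)$ and $\mathcal P'(A_2)$. The mismatch of $\Phi_1$ and $\Phi_2'*\tilde F'$ does not depend on the local choice of $\tilde F'$. It is therefore an element $a_\psi\in k\varrho$.

**Proposition 4.3.** *Suppose that $\Phi_1\bmod t^2$ has a pole along $S$ and that $a_\psi=0$. Then $\mu=0$.*

*Proof.* By admissibility, $\Phi_1^*y\equiv x^q+t\beta(x)\pmod{t^2}$, where $\beta$ has a simple pole. So $d\Phi_1/t\bmod t$ is a nonzero invariant section of $K^{1-q}(2S)$. We take it as $\omega$. Choose a prolongation $A_3$ of $A_1$.

Let $(\tilde V,\tilde S)$ be a local lifting of $(X,S)$ to $W_2$. Put $V^*=V_2*\tilde V$, where $V_2$ comes from the deformation of $\mathfrak X$ over $A_2$ given by $\Phi_2'$. On the completions at each point over $S$, choose $\tilde F'$ with
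$$\tilde F'^*\tilde x\in(y),$$
where $\tilde x$ is an equation of $\tilde S$. This condition is intrinsic: it says that $\tilde F'$ sends the $W_2$-points of its source into $\tilde S$.

Since $a_\psi=0$, the maps $\Phi_1$ and $\Phi_2'*\tilde F'$ have a common equation $G$ over $A_1$. The construction of Step I, applied to $(V^*,V_1',\Phi_1,G)$, gives a $\mathcal B$-torsor $\mathcal Q(\tilde V,\tilde S)$ on $V$, which classifies admissible liftings to $A_3$.

*This torsor does not depend on $\tilde F'$.* Another choice differs by $p\eta(y)$ with $\eta(0)=0$, and it replaces $G$ by
$$G-\mu t^n\eta(y)(y-x^q).$$
Evaluated over $A_3$ on a lifting of $\Phi_1$, the additional term becomes $-\mu t^{n+1}\eta(x^q)\beta(x)$. This has no pole, so admissibility is unchanged.

It follows that $\mathcal Q$ is functorial for isomorphisms of pairs $(\tilde V,\tilde S)$. It is compatible with $\pi_1$ and $\pi_2$, since all the other data are invariant.

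*We next compute the action of automorphisms.* For $\xi\in T(-S)$, the automorphism $1+p\xi$ induces $1+\mu t^n\xi$ on $V^*$. Lift the latter to $A_3$, and compose it with a lifting of $\Phi_1$. By Taylor's formula, this changes the lifting by
$$\mu t^n\langle\xi,d\Phi_1\rangle=\mu t^{n+1}\langle\xi,\omega\rangle.$$
The higher terms vanish. For $n\ge2$ this is because $t^{2n}=0$. For $n=1$ it is because $t^3=0$ and $p\mid\binom q2$. So $1+p\xi$ acts on $\mathcal Q$ by translation by $\pm\mu\langle\xi,\omega\rangle$.

Finally, take $(\tilde U_i,\tilde S_i)$ and $g_{ij}$ as in §3, and choose sections $\sigma_i$ of $\mathcal Q(\tilde U_i,\tilde S_i)$. The $\mathcal B$-valued cochain $g_{ij}\sigma_j-\sigma_i$ has coboundary $\pm\mu\langle o,\omega\rangle$. Proposition 3.1 now gives $\mu=0$. ∎

### 4.4. Step III: Construction of deformations

**Proposition 4.4.** *In type I, $\mathfrak X$ carries a Frobenius pair over $W_n$ for every $n$.*

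*Proof.* Suppose that a pair over $W_n$ is given, and put $A_1=A_2=W_{n+1}$. By Corollary 2.6, both torsors have invariant sections $\Phi_1$ and $\Phi_2'$. Let $a$ be their mismatch. Both maps have poles modulo $p^2$, because $\mathcal K$ and $\mathcal K'$ are nontrivial.

For $\mu\in k$, let
$$\psi:W_{n+1}\times_kW_2=W_{n+1}\oplus k\cdot(0,p)\to W_{n+1}$$
be the $W$-homomorphism with $\psi(0,p)=\mu p^n$. We have $\Phi_2'*(\Phi_2'\bmod p^2)=\Phi_2'$. So $\Phi_2'*\tilde F'$ differs from $\Phi_2'$ by $\mu p^n$ times $(\tilde F'-\Phi_2')/p$. Thus $a_\psi=a+\mu\varrho'$, where $\varrho'\neq0$ is the polar part of $\Phi_2'$ modulo $p^2$.

Choose $\mu$ so that $a_\psi=0$. Proposition 4.3 gives $\mu=0$. Hence $a=0$, and the pair extends to $W_{n+1}$. ∎

**Proposition 4.5.** *In type II, for every $n\geq2$, some étale cover of $\mathfrak X$ carries a Frobenius pair over a ring*
$$A=W[t]/(t^n,\,p-\nu),\qquad\nu\in t^2W[t].$$
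*It can be chosen so that, modulo $t^2$, the map $\Phi$ has a pole and the deformation of the cover is nontrivial.*

*Proof.* For $n=2$, start with the constant pair over $k[t]/(t^2)$. Add $b$ to $\Phi$, and add to $\Phi'$ the multiple of $b'$ that cancels the resulting mismatch. This multiple is nonzero, so the deformation of $\mathfrak X$ is nontrivial by Corollary 2.6.

Suppose that such a pair is given over $A$. For $\lambda\in k$, with Teichmüller representative $[\lambda]$, consider the prolongation
$$A(\lambda)=W[t]/(t^{n+1},\,p-\nu-[\lambda]t^n).$$
In $A(\lambda)\times_kW_2$, writing $t$ for $(t,0)$, we have $p=\nu+[\lambda]t^n+(0,p)$. Dividing by $(0,p)-[\mu]t^n$ therefore gives a homomorphism
$$\psi:A(\lambda)\times_kW_2\to A(\lambda+\mu),\qquad\psi(0,p)=\mu t^n.$$

The operation $*$ defines a map $\mathcal P(A(\lambda))\times\mathcal K\to\mathcal P(A(\lambda+\mu))$, equivariant for $(\eta_1,\eta_2)\mapsto\eta_1+\mu\eta_2$. Hence
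$$[\mathcal P(A(\lambda))]=[\mathcal P(A(0))]+\lambda\kappa,$$
and likewise for $\mathcal P'$.

Frobenius pairs pull back to étale covers, by Lemma 1.3(ii). By Proposition 2.5(ii), we may thus assume that the classes for $\lambda=0$ are multiples of $\kappa$ and $\kappa'$. Then there are $\lambda_1,\lambda_2$ such that $\mathcal P(A(\lambda_1))$ and $\mathcal P'(A(\lambda_2))$ have invariant sections $\Phi_1$ and $\Phi_2'$.

Take $\psi$ as above with $\lambda=\lambda_2$ and $\mu=\lambda_1-\lambda_2$. Adding a multiple of $b$ to $\Phi_1$ makes $a_\psi=0$ and does not change $\Phi_1$ modulo $t^2$. Proposition 4.3 gives $\lambda_1=\lambda_2$. So $\psi$ is the first projection, $a_\psi$ is the ordinary mismatch, and we obtain a pair over $A(\lambda_1)$. ∎

### 4.5. Step IV: Uniformization

We now complete the proof of Theorem 4.1.

In type I, $H^1(T)=0$ on every étale cover, so each $R_{\mathfrak Y}$ is a quotient of $W$. By Proposition 4.4, $R_{\mathfrak Y}=R=W$.

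In type II, each $R_{\mathfrak Y}$ has a one-dimensional tangent space over $W$. So $R_{\mathfrak Y}=W[[t]]/I$ with $I\subset(p,t^2)$. There is no lifting to $W_2$, so $I\not\subset(p,t)^2$. Hence the maximal ideal of $R_{\mathfrak Y}$ is generated by $t$, and $p\in(t^2)$.

The transition maps are surjective by (8), and the lengths of these rings are unbounded by Proposition 4.5. Therefore $R$ is a complete discrete valuation ring, and $R\neq W$. If $R$ has characteristic $p$, we are in case (ii).

Suppose that $R$ has characteristic $0$. Then $R$ is finite over $W$, so $\operatorname{Aut}_W(R)$ is finite. The profinite fundamental group of $\mathfrak X$ acts continuously on $R$, so an open normal subgroup acts trivially. By (8), the corresponding cover $\mathfrak Y$ has $R_{\mathfrak Y}=R$. Its universal deformation is algebraizable by Grothendieck's existence theorem, since $K$ is ample. Embed $R$ in $\mathbb C$.

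Since $\mathfrak Y$ is coreless, the invariant sections of each $K^m$ form a space of dimension at most $1$. By semicontinuity, the same holds for $\mathfrak Y_{\mathbb C}$.

Margulis' theorem says that a non-arithmetic lattice in $\mathrm{PSL}_2(\mathbb R)$ has finite index in its commensurator (cf. [Ma], Chapter IX; [Mo2], Theorem 2.5). The components of the two curves of $\mathfrak Y_{\mathbb C}$ are mutually commensurable. If they were not arithmetic, each would have a unique orbifold covering map to the quotient of the upper half-plane by the commensurator. All automorphic forms for the commensurator would then give invariant sections, contradicting the dimension bound for large $m$.

Hence the components are Shimura curves. The maps $\pi_1,\pi_2$ are étale, so they are given by elements of the commensurator. This is case (i). ∎

## 5. Frobenius-projective structures and lifting to the Witt ring

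A **Frobenius-projective structure of level $f$** on $X$ is a maximal atlas of local étale maps to $\mathbb P^1$ whose transition maps are Möbius transformations with $q$-th powers as coefficients (cf. [Ho]). We say that $\mathfrak X$ **preserves** it if its two pull-backs to $Z$ agree.

Let $\mathrm{Fr}$ be the absolute Frobenius. A preserved structure gives a $\mathbb P^1$-bundle $E$ on $\mathfrak X$ such that $\mathrm{Fr}^{f*}E$ has an invariant section transversal to the canonical connection. Thus $\mathrm{Fr}^{f*}E$ is an invariant indigenous bundle (cf. [Ho]; [Wa], §3). We also use that indigenous bundles have no nontrivial automorphisms and form a torsor under $K^2$ (cf. [Mo1], Chapter I, §2).

**Theorem 5.1.** *For an optimal correspondence $\mathfrak X$, the following are equivalent.*

(a) *$\mathfrak X$ preserves no Frobenius-projective structure of level $f$.*

(b) *$\mathfrak X$ lifts to $W_2$.*

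(c) *$\mathfrak X$ lifts to $W$.*

(d) *$R=W$.*

*In this case the lifting to $W$ is unique, and its generic fiber is a Hecke correspondence of Shimura curves. If $\mathfrak X$ defines an optimal tower $(X_n)$, then $(X_n)$ is the reduction of a tower of Shimura curves.*

*Proof.* Let $\mathfrak Y\to\mathfrak X$ be a normalized cyclic étale cover of degree prime to $p$. By §4.5, condition (d) holds exactly when $\mathfrak Y$ has type I.

If (d) holds, then $R_{\mathfrak X}=W$ by (8). This gives (c) and uniqueness. The argument of §4.5 applies to this lifting, and its iterated fiber products lift the curves $X_n$. Clearly (c) implies (b), and (b) implies (d) by Corollary 2.6. It remains to show that (a) is equivalent to type I.

*Type II.* The section $b$ is an eigenvector of the Galois group of $\mathfrak Y/\mathfrak X$. So it descends to an invariant section of $M^q(S)/M$, where $M$ is a twist of $T$ by a torsion line bundle. In a local trivialization of $M$, it is represented by a rational function $w$, well defined up to $w\mapsto\alpha^qw+\beta^q$ with $\alpha$ a unit.

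The function $w$ has simple poles along $S$. Its differential has no zeros, because $db\sim\omega$. Thus the functions $w$ are étale maps to $\mathbb P^1$, and they define a structure of level $f$ preserved by $\mathfrak X$.

*Type I.* We may work on $\mathfrak Y$. Let $P$ be the torsor of liftings of the $p$-Frobenius on its lifting to $W_2$, and let $\bar P$ be the $\mathbb P^1$-bundle compactifying $P$. By (3), $\bar P$ has a connection for which the derivative of a section $\Phi$ is $\zeta(\Phi)$. Since $C\zeta(\Phi)=1$, no local section of $P$ is horizontal.

The map (5) exists for every $f\geq1$, because $H^1(T^q(S))=0$ and $\kappa\neq0$. It defines a section of $\mathrm{Fr}^{(f-1)*}\bar P$ with simple poles along $S$. The derivative of this section is a nonzero invariant section of $K^{1-q}(2S)$, so it vanishes nowhere. Hence $\mathrm{Fr}^{(f-1)*}\bar P$ is an invariant indigenous bundle.

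Suppose that a structure of level $f$ is preserved, with associated bundle $E$. Since $H^0(K^2)=0$, there is an invariant isomorphism of bundles with connection
$$\mathrm{Fr}^{j*}\bar P\cong\mathrm{Fr}^{(j+1)*}E\tag{9}$$
for $j=f-1$.

If (9) holds for some $j\ge1$, Cartier descent gives an isomorphism of the underlying bundles for $j-1$. The two connections differ by an invariant section of $K\otimes\mathrm{Fr}^{(j-1)*}\operatorname{ad}\bar P$. This bundle is filtered by line bundles of degrees $1-p^j$, $1$ and $1+p^j$. By (1), none of these degrees lies in $e\mathbb Z$, so the connections agree.

By descending induction, (9) holds for $j=0$. Then $P$ has local horizontal sections, a contradiction. ∎

## References

[Be] P. Beelen, *Graphs and recursively defined towers of function fields*, J. Number Theory 108 (2004).

[DI] P. Deligne, L. Illusie, *Relèvements modulo $p^2$ et décomposition du complexe de de Rham*, Invent. Math. 89 (1987).

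[DT] F. Diamond, R. Taylor, *Non-optimal levels of mod $l$ modular representations*, Invent. Math. 115 (1994).

[El] N. Elkies, *Explicit modular towers*, arXiv:math/0103107.

[HP] E. Hallouin, M. Perret, *Recursive towers of curves over finite fields using graph theory*, Moscow Math. J. 14 (2014).

[Ho] Y. Hoshi, *Frobenius-projective structures on curves in positive characteristic*, Publ. RIMS 56 (2020).

[Ih1] Y. Ihara, *Some remarks on the number of rational points of algebraic curves over finite fields*, J. Fac. Sci. Univ. Tokyo 28 (1981).

[Ih2] Y. Ihara, *Lifting curves over finite fields together with the characteristic correspondence $\Pi+\Pi'$*, J. Algebra 75 (1982).

[Ih3] Y. Ihara, *On $(\infty\times p)$-adic uniformization of curves mod $p$ with assigned many rational points*, RIMS Kôkyûroku 2120.

[Kr1] R. Krishnamoorthy, *Correspondences without a core*, Algebra Number Theory 12 (2018).

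[Kr2] R. Krishnamoorthy, *Rank 2 local systems, Barsotti–Tate groups, and Shimura curves*, arXiv:1711.04797.

[Ma] G. A. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[Mo1] S. Mochizuki, *A theory of ordinary $p$-adic curves*, Publ. RIMS 32 (1996).

[Mo2] S. Mochizuki, *Correspondences on hyperbolic curves*, J. Pure Appl. Algebra 131 (1998).

[Pa] M. Papikian, *Modular varieties of $\mathcal D$-elliptic sheaves and the Weil–Deligne bound*, J. Reine Angew. Math. 626 (2009).

[Sc] M. Schlessinger, *Functors of Artin rings*, Trans. Amer. Math. Soc. 130 (1968).

[Wa] Y. Wakabayashi, *Quantization on algebraic curves with Frobenius-projective structure*, arXiv preprint, 2020.

[Xi] J. Xia, *On the deformation of a Barsotti–Tate group over a curve*, arXiv:1303.2954.
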